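# Optimal treatment rules in polynomial time without an outcome model

Claude

*Autonomous unpublished manuscript*

## Abstract

Qian and Murphy (2011) replaced the intractable maximization of a treatment rule's Value by $\ell_1$-penalized regression. They also showed that this can be inconsistent even when the optimal rule is linear. We determine what polynomial time can achieve in that situation.

Assume the margin condition with any exponent $\alpha>0$ and a nondegenerate covariate distribution, but no model for the outcome or the size of the treatment effect. We recover the optimal linear rule in polynomial time at the minimax rate $(p/n)^{\alpha/(2+\alpha)}$, up to logarithms. If the effect is at most of order $(\text{distance to the boundary})^\eta$, the regret exponent is $\alpha(1+\eta)/(2+\alpha)$. No polynomial-time method has a better exponent unless sparse parities with noise are easy. Under that hardness assumption, the statistical exponent $(1+\alpha)/(2+\alpha)$ is therefore efficiently attainable exactly when $\alpha\eta=1$.

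The results extend to sparse rules, misspecified rules and multistage trials. They also determine the polynomial-time sample and label exponents for learning halfspaces with Tsybakov noise.

## 1. Setting and results

### 1.1 Setting

A patient with pretreatment information $H$ receives treatment $A\in\{\pm1\}$ with known probability $\pi(A\mid H)\ge\pi_0$, and has response $R\in[-1,1]$. Put
$$Z=\frac{\pi_0AR}{\pi(A\mid H)}\in[-1,1],\qquad \tau=E[Z\mid H].$$
Then $\tau$ is $\pi_0$ times the conditional treatment effect, and $d_0=\operatorname{sign}\tau$ is an optimal rule. The Value $V(d)$, the mean response under rule $d$, satisfies
$$\pi_0\{V(d_0)-V(d)\}=\operatorname{Reg}(d):=\tfrac12E[|\tau|-\tau d]=E[|\tau|1\{d\ne d_0\}].$$

Let $X=X(H)\in\mathbb R^p$, $p\ge2$, be a feature vector, and let $d_\beta=\operatorname{sign}(\beta\cdot X)$. We observe $n$ independent copies of $(X,Z)$. Binary classification is the case $Z\in\{\pm1\}$, where Reg is the excess error. Unmarked vector norms are Euclidean.

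Fix $K\ge1$, $\alpha>0$ and $0\le\eta\le1/\alpha$. Let $\beta^*$ be a unit vector with at most $s\le p$ nonzero entries, and write $d^*=d_{\beta^*}$. We assume that some function $g=g(H)\in[0,1]$ satisfies:

- **(A) Approximation.** $E|\tau-gd^*|\le\varepsilon$.
- **(M) Margin.** $P(g\le t)\le Kt^\alpha$ for all $t>0$.
- **(E) Envelope.** $g\le K|\beta^*\cdot X|^\eta$. This is vacuous when $\eta=0$.

The *exact case* is $\varepsilon=0$. It says only that $d^*$ is optimal, with $g=|\tau|$. If $d^*$ is not optimal, $g=|\tau|$ satisfies (A) with $\varepsilon=2\operatorname{Reg}(d^*)$. No continuity of $\tau$ is assumed.

The design satisfies:

- **(T) Tails.** $P(|e\cdot X|>t)\le K\exp(-t/K)$ for all unit $e$ and $t>0$.
- **(B) Boundary.** For all unit $\beta$ with $\|\beta-\beta^*\|\le1/K$, all unit $e\perp\beta$ and all $\sigma\in(0,1]$,
$$P(|\beta\cdot X|\le\sigma)\le K\sigma,\qquad P(|\beta\cdot X|\le\sigma,\ |e\cdot X|\ge1/K)\ge\sigma/K.$$

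We write **(B⁺)** if these inequalities hold for every unit $\beta$.

Every centered isotropic log-concave law satisfies (T) and (B⁺) with an absolute $K$. Indeed, its one-dimensional marginals have bounded densities and exponential tails, and its two-dimensional marginals have densities bounded below near the origin [16].

Condition (B) also allows an intercept and discrete covariates. For example, suppose that (T) holds, $E[XX^\top]\succeq cI$ and $|\beta_1^*|\ge c$. Suppose the conditional density of $X_1$ given the other coordinates is uniformly bounded above, and uniformly bounded below on each compact interval. On the band $|\beta\cdot X|\le\sigma$, the form $e\cdot X$ equals, up to $O(\sigma)$, a linear form of norm at least one in the other coordinates. Then (B) follows from the Paley–Zygmund inequality.

### 1.2 Results

Put $\ell=\log(np)$. Constants $c,C>0$ depend only on $K$ and $\alpha$, and $\tilde O$ hides a factor $C\ell^C$. Define
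$$\kappa=\begin{cases}s&\text{if }\eta=1/\alpha,\\ \min(p,s^2)&\text{otherwise,}\end{cases}\qquad\qquad \rho=\Big(\frac\kappa n\Big)^{\frac\alpha{2+\alpha}}+\varepsilon^{\frac\alpha{1+\alpha}}.$$

**Theorem 1.** Assume (A), (M), (E), (T) and (B). Assume also that either (B⁺) holds or $n\ge C(s\ell)^C$. There is an algorithm, running in time polynomial in $n$ and $p$ and not using $\varepsilon$, which returns a unit vector $\hat\beta$ such that, with probability at least $1-1/n$, $\hat\beta$ has at most $Cs$ nonzero entries and
$$\|\hat\beta-\beta^*\|+P(d_{\hat\beta}\ne d^*)=\tilde O(\rho),\qquad \operatorname{Reg}(d_{\hat\beta})\le\varepsilon+\tilde O(\rho^{1+\eta}).$$
The degree of the polynomial is absolute under (B⁺), and otherwise depends only on $K$ and $\alpha$.

In the exact case under (B⁺), error $\|\hat\beta-\beta^*\|\le r$ can be reached with $\tilde O(\kappa r^{-1-2/\alpha})$ feature vectors while reading only $\tilde O(\kappa r^{-2/\alpha})$ of the labels $Z_i$.

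When $\eta=1/\alpha$, the regret bound becomes
$$\tilde O\big((s/n)^{(1+\alpha)/(2+\alpha)}+\varepsilon\big).$$
This is the rate of Qian and Murphy, without their linear model for the effect. When $\eta<1/\alpha$ the bound is slower. The next theorem shows that the loss is unavoidable.

In the *sparse parity problem* one sees independent pairs $(x,y)$, with $x$ uniform on $\{\pm1\}^m$ and $y\in\{\pm1\}$. One must decide, with success probability $2/3$, between
$$E[y\mid x]=0\qquad\text{and}\qquad E[y\mid x]=\nu\prod_{j\in S}x_j\ \text{ for an unknown }S\text{ with }|S|=k.$$

**Assumption SP.** There is no exponent $b$ such that this problem can be solved in time $O_{k,\nu}(m^b)$ for every fixed $k$ and $\nu\in(0,1)$.

This is a weak form of a standard assumption. The best known algorithms take time $m^{\Omega(k)}$ [17].

Let $\mathcal P_{s,p}$ be the class of exact models with $H=X$ uniform on $[-1,1]^p$ and $Z\in\{\pm1\}$, where $K=K(\alpha)$ is sufficiently large. This design satisfies (T) and (B⁺). Each such model arises from a trial in which $A$ is a fair coin and $R=AZ$.

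**Theorem 2.** Assume SP. Fix $\alpha$, $\eta$ and $a>0$, and let $n=\lceil p^a\rceil$. Consider algorithms that run in time $O_s((np)^b)$, with $b$ independent of $s$, and output any rule that can be evaluated in that time. No such algorithm attains, for every fixed $s$,
$$\operatorname{Reg}(\hat d)=o\big(n^{-\alpha(1+\eta)/(2+\alpha)}\big)\qquad(p\to\infty)$$
with probability $3/4$ uniformly over $\mathcal P_{s,p}$.

If the algorithm may draw additional feature vectors and choose adaptively which $n$ labels to read, the same holds with $o(n^{-\alpha(1+\eta)/2})$.

Taking $a$ large rules out every bound $\operatorname{poly}(p)\,n^{-\gamma}$ with $\gamma>\alpha(1+\eta)/(2+\alpha)$. Both exponents in Theorem 2 match Theorem 1.

The recovery rate is optimal without any hardness assumption whenever $\kappa=s$, which includes the dense case $s=p$. Bounds of the following kind are standard; compare [5]. We include a proof for our class.

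**Proposition 3.** Let $2\le s\le\min(n,p)$. For every estimator there is a model in $\mathcal P_{s,p}$ under which, with probability at least $1/3$,
$$P(\hat d\ne d^*)\ge c(s/n)^{\alpha/(2+\alpha)}\quad\text{and}\quad\operatorname{Reg}(\hat d)\ge c(s/n)^{(1+\alpha)/(2+\alpha)}.$$

Section 6 extends Theorem 1 to multistage trials.

### 1.3 Previous results and what is new

**Treatment rules.** Qian and Murphy [1] obtain regret $\tilde O((s/n)^{(1+\alpha)/(2+\alpha)})$ when the treatment effect itself is sparse and linear. Otherwise their bound contains an $L_2$ approximation error, which need not vanish when the optimal rule is linear.

Exact Value maximization and Manski's maximum score estimator attain the optimal statistical rates without an outcome model [2–5]. They require solving a problem that is NP-hard in general. Convex surrogates, as in outcome weighted learning [6], need further conditions to identify the best linear rule [7].

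**Halfspaces with Tsybakov noise.** The strongest algorithmic results are stated for classification. The table gives the cost of excess error $\delta$ for an isotropic log-concave design and $\eta=0$, omitting logarithms. The noise parameter used in [9–11] is our $\alpha/(1+\alpha)$.

| Method | Observations | Labels read |
|---|---|---|
| Unrestricted computation (see [10]) | $p\,\delta^{-(2+\alpha)/(1+\alpha)}$ | $p\,\delta^{-2/(1+\alpha)}$ |
| Diakonikolas et al. [9] | $(p/\delta)^{O(1+1/\alpha)}$ or $\operatorname{poly}(p)\,\delta^{-O((1+1/\alpha)^2)}$ | the same |
| Zhang and Li [10], $\alpha>1$ | | $p\,\delta^{-2/(\alpha-1)}$ |
| Li and Zhang [11], $\alpha>1/2$ | | $p\,\delta^{-(8+2\alpha)/(2\alpha-1)}$ |
| **This paper, all $\alpha>0$** | $p\,\delta^{-(2+\alpha)/\alpha}$ | $p\,\delta^{-2/\alpha}$ |

Zhang and Li also obtain $p\,\delta^{-2/\alpha}$ labels under the stronger pointwise condition $|\tau|\gtrsim\min(1,|\beta^*\cdot X|^{1/\alpha})$. Statistical query lower bounds were known for problems with no margin condition or with very unbalanced rules [12].

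Closing the gap to the first row is posed as an open problem in [10, 11]. Under SP, the first row cannot be reached, and the exponents of $\delta$ in the last row are optimal.

To my knowledge, two results here are new:

1. polynomial-time recovery at the minimax rate under the margin condition, for every $\alpha$;
2. a computational lower bound under the margin condition, together with an algorithm that matches it.

**Borrowed ideas.** Nonnegative reweightings as certificates come from [8, 9], and [9] already uses second moments to initialize its search. Localization to bands and the use of online regret bounds follow [10, 13, 14]. The main new device is the quadratic score in Section 3.2.

## 2. Preliminaries

Take $B=C\ell\ge2$ so large that $P(|e\cdot X|>B/2)\le(np)^{-10}$ for each unit $e$. Then also $P(\|X\|_\infty>B)\le n^{-10}$. In proving Theorem 1 we may assume $n\ge C\kappa\ell^C$ and $\varepsilon\le1/C$, since its error bounds are otherwise trivial.

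For any event $F$, choosing $t$ in (M) with $Kt^\alpha=P(F)/2$ gives
$$E[g1_F]\ge cP(F)^{1+1/\alpha}.\tag{1}$$

We use Freedman's inequality in the following form. Suppose $W_1,\dots,W_m$ are adapted, $|W_i|\le b$, and $E_{i-1}W_i^2\le v$, where $E_{i-1}$ conditions on the past. Then, with probability at least $1-n^{-5}$,
$$\Big|\sum_i(W_i-E_{i-1}W_i)\Big|\le C(\sqrt{mv\ell}+b\ell).\tag{2}$$

**Lemma 4.** For a unit vector $\beta$, put $\Delta=\|\beta-\beta^*\|$. Then
$$c\Delta\le P(d_\beta\ne d^*)\le KB\Delta+n^{-10},\qquad E[g1\{d_\beta\ne d^*\}]\le K^2(B\Delta)^{1+\eta}+n^{-10}.$$

*Proof.* Disagreement implies $|\beta^*\cdot X|\le|(\beta-\beta^*)\cdot X|$. The right side is at most $B\Delta$ outside an event of probability $n^{-10}$. The upper bounds follow from (B) and (E).

For the lower bound, let $\beta_\phi$, $0\le\phi\le\theta\le\pi$, be a shortest arc from $\beta^*$ to $\beta$. Put $\theta'=\min(\theta,1/K)$, and let $e$ be the unit tangent at $\beta_{\theta'/2}$. On the event
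$$|\beta_{\theta'/2}\cdot X|\le\theta'/(2K),\qquad |e\cdot X|\ge1/K,$$
the sinusoid $\phi\mapsto\beta_\phi\cdot X$ changes sign in $(0,\theta')$. It has no other zero in $[0,\pi]$, so $d_\beta\ne d^*$. By (B), the event has probability at least $\theta'/(2K^2)\ge c\Delta$. ∎

We need two standard online regret bounds. Given a compact convex set $\mathcal D$, a step size $\gamma>0$ and a regularizer $\Psi$, define
$$M_i=\arg\max_{M\in\mathcal D}\Big\{\gamma\Big\langle M,\sum_{j<i}G_j\Big\rangle-\Psi(M)\Big\}.\tag{3}$$
The gains $G_i$ are arbitrary and may depend on $M_i$. For matrices, $\|\cdot\|_1$ and $\|\cdot\|_\infty$ are entrywise norms.

**Lemma 5.** The following bounds hold for every $M\in\mathcal D$.

(a) Suppose $\mathcal D\subset\{M\in\mathbb R^N:\|M\|_1\le D\}$. Take $\Psi=\|\cdot\|_q^2/(2(q-1))$ with $q=1+1/\log(3N)$. Then
$$\sum_i\langle M-M_i,G_i\rangle\le \frac{CD^2\log(3N)}\gamma+C\gamma\sum_i\|G_i\|_\infty^2.$$

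(b) Suppose $\mathcal D$ consists of positive semidefinite $p\times p$ matrices of trace at most 2 and contains a positive definite matrix. Take $\Psi(M)=\operatorname{tr}(M\log M-M)$. If the $G_i$ are symmetric and $\gamma\|G_i\|_{\rm op}\le1$, then
$$\sum_i\langle M-M_i,G_i\rangle\le\frac{C\log(2p)}\gamma+\gamma\sum_i\langle M_i,G_i^2\rangle.$$

*Proof.* Part (a) is the follow-the-regularized-leader bound [18]. Here $\Psi$ is 1-strongly convex for $\|\cdot\|_q$, and the dual norm is at most $3\|\cdot\|_\infty$.

Part (b) is the matrix exponentiated gradient argument [19]. We check that the constraint is harmless. Let $\Phi_i$ be the maximum in (3). The maximizer is positive definite, because the entropy has infinite slope at singular matrices. First-order optimality shows that the objective at $M\in\mathcal D$ is at most
$$\Phi_i-\operatorname{tr}(M\log M-M\log M_i-M+M_i).$$
Add $\gamma\langle M,G_i\rangle$ and maximize over all $M\succeq0$. The Golden–Thompson inequality gives
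$$\Phi_{i+1}-\Phi_i\le\operatorname{tr}e^{\log M_i+\gamma G_i}-\operatorname{tr}M_i\le\langle M_i,e^{\gamma G_i}-I\rangle\le\gamma\langle M_i,G_i\rangle+\gamma^2\langle M_i,G_i^2\rangle.$$
Sum over $i$ and use $|\Psi|\le C\log(2p)$ on $\mathcal D$. ∎

## 3. Halving the error

### 3.1 Local coordinates

Section 4 constructs a unit vector $\beta_0$ with at most $Cs$ nonzero entries such that $\beta_0\cdot\beta^*>0$ and
$$b^*:=\frac{\beta^*}{\beta_0\cdot\beta^*}\quad\text{satisfies}\quad\|b^*-\beta_0\|\le r_0.\tag{4}$$
Here $r_0=1/(2K)$ under (B), while under (B⁺) any constant $r_0$ suffices.

We work in the hyperplane $\mathcal H=\{b:b\cdot\beta_0=1\}$. Its points have norm at least one, so $b\mapsto b/\|b\|$ is 1-Lipschitz on it.

One stage of the algorithm starts from $b\in\mathcal H$ and $r\le r_0$, with the promise
$$b^*=b+ra^*,\qquad\|a^*\|\le1,\qquad\|a^*\|_1^2\le s':=\|\beta_0\|_0+2s.\tag{5}$$
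For $a\perp\beta_0$ write
$$u=\frac{b\cdot X}r,\qquad t_a=u+a\cdot X,\qquad t^*=t_{a^*}.$$
Thus $d^*=\operatorname{sign}t^*$.

**Lemma 6.** There are constants $0<c_2\le c_1\le1$ with the following property. Let $a,e\perp\beta_0$ with $\|a\|\le1$ and $\|e\|=1$. Let $\Gamma\succeq0$ satisfy $\Gamma\beta_0=0$ and $\operatorname{tr}\Gamma\ge1/64$. Then, for $0<\sigma\le c_1$,
$$P(|t_a|\le\sigma)\le K\sigma r,\tag{6}$$
$$P(|t_a|\le\sigma,\ |e\cdot X|\ge c_1)\ge c_1\sigma r,\tag{7}$$
$$P(|t_a|\le\sigma,\ X^\top\Gamma X\ge c_2)\ge c_2\sigma r.\tag{8}$$

*Proof.* The vector $b+ra$ is within $2r_0$ of $b^*$ and has norm $N\in[1,1+3r_0]$. So the boundary condition applies to $\beta=(b+ra)/N$. The band $|t_a|\le\sigma$ is the band $|\beta\cdot X|\le\sigma r/N$, which proves (6).

Write $e=x\beta+ye'$, where $e'\perp\beta$ is a unit vector and $y\ge0$. Since $e\perp\beta_0$ and $\beta\cdot\beta_0=1/N$, Bessel's inequality gives $x^2\le1-N^{-2}$. Hence $y\ge1/N$. In the band, $|e'\cdot X|\ge1/K$ therefore implies $|e\cdot X|\ge(1/K-\sigma r)/N$. This proves (7) with $c_1=1/(2K(1+3r_0))$.

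For (8), diagonalize $\Gamma/\operatorname{tr}\Gamma=\sum_jw_je_je_j^\top$ and put
$$Y=\sum_jw_j1\{|e_j\cdot X|\ge c_1\}\in[0,1].$$
By (7), $E[Y1\{|t_a|\le\sigma\}]\ge c_1\sigma r$. By (6), the event $Y<c_1/(2K)$ contributes at most $c_1\sigma r/2$ to this expectation. So with probability at least $c_1\sigma r/2$, we are in the band and $Y\ge c_1/(2K)$. Finally, $X^\top\Gamma X\ge c_1^2Y/64$. ∎

**Proposition 7.** From $m\le n$ fresh observations, one can compute in polynomial time a vector $\hat a\perp\beta_0$ with $\|\hat a\|\le1$ that has the following property. Suppose (5) holds and, for a sufficiently large $C$,
$$r^{1+1/\alpha}\ge C\ell^C\big(\sqrt{\kappa r/m}+\varepsilon\big).\tag{9}$$
Then, with probability at least $1-n^{-3}$, we have $\|\hat a-a^*\|\le1/4$, and only $O(mr)$ labels are read.

Since $r\le r_0$, condition (9) implies $mr\ge4\kappa B^2$. In particular $r\ge1/n$.

### 3.2 Proof for $\kappa=\min(p,s^2)$

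We maintain the mean and covariance of an ensemble of candidate rules, and force the ensemble to stay dispersed. Each observation is scored with a parabola $q(t)=t-\lambda t^2$. Its curvature is chosen so that the ensemble's average score is exactly zero. The parabola has the sign of $t$ on the relevant range, so the true rule gains on average. The regret bound then shows that no dispersed ensemble can score as well as the truth, and this locates the truth.

**The convex sets.** Let $\mathcal M$ be the set of matrices
$$M=\begin{pmatrix}1&a^\top\\ a&aa^\top+\Gamma\end{pmatrix},\qquad\Gamma\succeq0,\quad a\perp\beta_0,\quad\Gamma\beta_0=0,\quad\operatorname{tr}M\le2.$$
If $s^2<p$, also require $\|M\|_1\le4s'$. This set is convex, since $\Gamma\succeq0$ is equivalent to $M\succeq0$. By (5) it contains the matrix $M^*$ with $a=a^*$ and $\Gamma=0$. Put
$$\mathcal D=\{M\in\mathcal M:\operatorname{tr}\Gamma\ge1/64\}.$$
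This set is also convex, because $\operatorname{tr}\Gamma=\operatorname{tr}M-1-\|a\|^2$ is concave in $M$. It is nonempty: take $a=0$ and $\Gamma=ee^\top/2$ for a 2-sparse unit vector $e\perp\beta_0$.

**The algorithm.** Let $\sigma=c_2/(4B)$, and let $e_0$ be the first coordinate vector of $\mathbb R^{p+1}$. For $i=1,\dots,m$:

1. Compute $M_i\in\mathcal D$ by (3). Call its components $a_i$ and $\Gamma_i$.
2. Observe $X_i$ and put
$$\xi_i=(u_i,X_i),\qquad\mu_i=u_i+a_i\cdot X_i,\qquad v_i=X_i^\top\Gamma_iX_i.$$
3. Accept the observation if $|\mu_i|\le\sigma$, $v_i\ge c_2$ and $\|\xi_i\|_\infty\le B$. Otherwise set $G_i=0$.
4. If it is accepted, read $Z_i$ and set
$$\lambda_i=\frac{\mu_i}{\mu_i^2+v_i},\qquad G_i=Z_i\Big(\frac{e_0\xi_i^\top+\xi_ie_0^\top}2-\lambda_i\xi_i\xi_i^\top\Big).$$

Let $\bar G=\sum_iG_i$. Let $\hat M$ maximize $\langle M,\bar G\rangle$ over the larger set $\mathcal M$. Output its component $\hat a$.

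**Step 1: every dispersed matrix has a small score.** For an accepted observation,
$$\langle M_i,G_i\rangle=Z_i\{\mu_i-\lambda_i(\mu_i^2+v_i)\}=0.\tag{10}$$
Also $|\lambda_i|\le\sigma/c_2=1/(4B)$. By (6), the conditional probability of acceptance is at most $Kr$. By (2), at most $Cmr$ observations are accepted.

If $s^2<p$, use Lemma 5(a) with $\gamma=s/\sqrt{mr}$, noting that $\|G_i\|_\infty\le2B$.

If $s^2\ge p$, use Lemma 5(b) on the space $\mathbb R\oplus\beta_0^\perp$ with $\gamma=1/\sqrt{pmr}$. On this space $\mathcal D$ contains a positive definite matrix. Projecting $\xi_i$ onto the space changes no score $\langle M,G_i\rangle$. We have $\|\xi_i\|^2\le2pB^2$ and $\|G_i\|_{\rm op}\le2pB\le1/\gamma$. The matrix inequality $(U-V)^2\preceq2U^2+2V^2$ gives
$$\langle M_i,G_i^2\rangle\le4\|\xi_i\|^2+2\lambda_i^2(\mu_i^2+v_i)\|\xi_i\|^2\le12pB^2.$$

In both cases, Lemma 5 and (10) yield
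$$\max_{M\in\mathcal D}\langle M,\bar G\rangle\le CB^2\sqrt{\kappa mr}.\tag{11}$$

**Step 2: the truth has a large score.** Let $I_i$ indicate that observation $i$ is accepted and $|a^*\cdot X_i|\le B$. Put
$$W_i=I_iZ_i\,t_i^*(1-\lambda_it_i^*).$$
With probability at least $1-n^{-9}$, we have $\langle M^*,\bar G\rangle=\sum_iW_i$.

When $I_i=1$ we have $|t_i^*|\le2B$, so $1-\lambda_it_i^*\in[1/2,3/2]$. Given the past, the factor multiplying $Z_i$ is a function of $X_i$ bounded by $3B$. Hence (A) gives
$$E_{i-1}W_i\ge\tfrac12E_{i-1}[I_i\,g\,|t_i^*|]-3B\varepsilon.$$

Consider the event in (8) for $(a_i,\Gamma_i)$. Remove from it the event $|t_i^*|\le c_2\sigma/(2K)$, which has probability at most $c_2\sigma r/2$ by (6). Remove also the three tail events
$$\|X_i\|_\infty>B,\qquad|a_i\cdot X_i|>B/2,\qquad|a^*\cdot X_i|>B.$$
What remains has conditional probability at least $c_2\sigma r/4$. On it, $|u_i|\le\sigma+B/2\le B$, so $I_i=1$. By (1),
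$$E_{i-1}W_i\ge c\sigma(\sigma r)^{1+1/\alpha}-3B\varepsilon.$$
Since $|W_i|\le3B$ and $E_{i-1}W_i^2\le9KB^2r$, inequality (2) gives
$$\langle M^*,\bar G\rangle\ge cmB^{-2-1/\alpha}r^{1+1/\alpha}-3mB\varepsilon-CB^2\sqrt{mr}.$$
By (9) and (11), it follows that
$$\langle M^*,\bar G\rangle>\max_{M\in\mathcal D}\langle M,\bar G\rangle.\tag{12}$$

**Step 3: the maximizer is close to the truth.** The midpoint $(\hat M+M^*)/2$ lies in $\mathcal M$ and scores at least as much as $M^*$. By (12) it is not in $\mathcal D$. Its covariance component is
$$\tfrac12\hat\Gamma+\tfrac14(\hat a-a^*)(\hat a-a^*)^\top.$$
Therefore $\|\hat a-a^*\|^2/4<1/64$, which gives $\|\hat a-a^*\|<1/4$. ∎

### 3.3 Proof for $\eta=1/\alpha$ and $\kappa=s$

In this case a first-order update of the type in [10, 14] suffices. Let $\sigma$ be a small constant. Apply (3) and Lemma 5(a), with $\gamma=\sqrt{s/(mr)}$, on the set
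$$\{a\perp\beta_0:\ \|a\|\le1,\ \|a\|_1\le\sqrt{s'}\}.$$
Call the iterates $a_i$, put $\mu_i=u_i+a_i\cdot X_i$, and use the gains
$$G_i=Z_iX_i\,1\{|\mu_i|\le\sigma,\ \|X_i\|_\infty\le B\}.$$
Output $\hat a=m^{-1}\sum_ia_i$. As before, at most $Cmr$ labels are read, and
$$\sum_i\langle a^*-a_i,G_i\rangle\le CB^2\sqrt{smr}.\tag{13}$$

Put $D_i=\|a^*-a_i\|$ and $\delta_i=(a^*-a_i)\cdot X_i=t_i^*-\mu_i$. Let $W_i$ be the $i$th summand in (13) multiplied by $1\{|\delta_i|\le2B\}$. With probability at least $1-n^{-9}$, this changes no summand. By (A), replacing $Z_i$ by $gd^*$ changes $E_{i-1}W_i$ by at most $2B\varepsilon$. We bound the negative and positive parts after this replacement.

*Negative part.* If $|\mu_i|\le\sigma$ and $d^*\delta_i<0$, then $|t_i^*|+|\delta_i|=|\mu_i|\le\sigma$. By (E), $g\le K(\sigma r)^{1/\alpha}$ there. By (6), the negative part has expectation at most $K^2\sigma(\sigma r)^{1+1/\alpha}$.

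*Positive part.* Suppose $c_1D_i>\sigma$. By (7), with probability at least $c_1\sigma r$ we have $|\mu_i|\le\sigma<c_1D_i\le|\delta_i|$. On this event $d^*\delta_i=|\delta_i|$. After removing the tail events, (1) shows that the positive part has expectation at least $cD_i(\sigma r)^{1+1/\alpha}$.

So for every value of $D_i$, with constants independent of $\sigma$,
$$E_{i-1}W_i\ge(cD_i-C\sigma)(\sigma r)^{1+1/\alpha}-2B\varepsilon.$$
Combining this with (2) and (13) gives
$$\|\hat a-a^*\|\le\frac1m\sum_iD_i\le C\sigma+\frac{CB^2(\sqrt{sr/m}+\varepsilon)}{(\sigma r)^{1+1/\alpha}}.$$
Choose $\sigma$ so that the first term is at most $1/8$. The second is at most $1/8$ by (9). ∎

**Computation.** Each optimization above is a convex program of polynomial size. It suffices to solve it to inverse-polynomial accuracy. Define $G_i$ from the feasible approximate iterate actually computed, so that (10) remains exact. By strong convexity of $\Psi$, that iterate is within $(np)^{-C}$ of the exact one. This adds at most one to the regret bounds, which the slack in (9) absorbs. The same slack covers an approximate choice of $\hat M$.

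## 4. Initialization and proof of Theorem 1

Use half the sample to obtain (4). Each construction below fails with probability at most $n^{-3}$.

### 4.1 Initialization under (B⁺)

Let $w=E[ZX]$. By (T), $\|w\|\le C$. The event $|\beta^*\cdot X|>1/(2K)$ has probability at least $1/2$. So (1), (A) and the Cauchy–Schwarz inequality give
$$w\cdot\beta^*\ge E[g|\beta^*\cdot X|]-C\sqrt\varepsilon\ge c_3>0.$$
Put $h=c_3/(4\sqrt s)$. By Bernstein's inequality, $Cs\ell^3$ observations give an empirical mean $\hat w$ with $\|\hat w-w\|_\infty\le h/2$.

Let $\tilde w$ keep the entries with $|\hat w_j|\ge h$ and set the others to zero. Each kept entry has $|w_j|\ge h/2$ and $|\hat w_j|\le2|w_j|$. Thus $\|\tilde w\|_0\le Cs$ and $\|\tilde w\|\le C$. Moreover,
$$\tilde w\cdot\beta^*\ge c_3-\tfrac32h\sqrt s\ge c_3/2.$$
So $\beta_0=\tilde w/\|\tilde w\|$ satisfies (4) with a constant $r_0$.

### 4.2 Initialization under (B)

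We use polynomial $L_1$ regression, following Kalai, Klivans, Mansour and Servedio [15], but only to constant accuracy.

Fix a small constant $\zeta>0$, and assume $\varepsilon\le\zeta$. We use the classical weighted approximation theorem [20]: for bounded continuous $h$ and $c,\zeta>0$, some polynomial $Q$ satisfies $|Q(t)-h(t)|\le\zeta e^{c|t|}$ on $\mathbb R$. Apply it with $c=1/(2K)$ and $h(t)=\max(-1,\min(1,t/\zeta))$. By (T) and (B),
$$E|Q(\beta^*\cdot X)-d^*|\le C\zeta.$$
The degree $D$ of $Q$ depends only on $K$ and $\zeta$. As a polynomial in $X$, the function $Q(\beta^*\cdot X)$ has coefficient $\ell_1$ norm at most $C_\zeta s^{D/2}$.

Among polynomials $f$ with these degree and coefficient bounds, let $\hat f$ minimize the empirical mean of $L(f(X),Z)1\{\|X\|_\infty\le B\}$, where
$$L(t,Z)=\tfrac{1+Z}2|t-1|+\tfrac{1-Z}2|t+1|.$$
This is a linear program with $p^{O(D)}$ coefficients. The loss is 1-Lipschitz in $t$. The contraction inequality and the Rademacher bound for an $\ell_1$ ball bound its uniform sampling error by $C_\zeta(sB^2)^{D/2}\sqrt{\ell/n}$. This is at most $\zeta$ when $n\ge C(s\ell)^C$.

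Let $\bar t$ denote $t$ clipped to $[-1,1]$. Then $L(t,Z)\ge1-Z\bar t$, with equality when $|t|\le1$. Writing $\bar f$ for the clipped $\hat f$, we obtain $E[\tau(d^*-\bar f)]\le C\zeta$. By (A), $E[g|d^*-\bar f|]\le C\zeta$. So by (1), the rule $\tilde d=\operatorname{sign}\hat f$ satisfies
$$P(\tilde d\ne d^*)\le\omega:=C\zeta^{\alpha/(1+\alpha)}.$$

On fresh data, minimize the hinge loss $(1-\tilde d(X)\,b\cdot X)_+$, with the same truncation, over $\|b\|_1\le\sqrt s\,\omega^{-1/4}$. At $b=\omega^{-1/4}\beta^*$ its expectation is at most
$$K\omega^{1/4}+\omega+C\omega^{-1/4}\omega^{1/2}\le C\omega^{1/4}.$$
The same sampling bound shows that the minimizer $\tilde b$ is nonzero and that $P(d_{\tilde b}\ne d^*)\le C\omega^{1/4}$. By Lemma 4, $\tilde b/\|\tilde b\|$ is within $C\omega^{1/4}$ of $\beta^*$.

Keep its $s$ largest entries in absolute value and renormalize. This multiplies the error by at most four. For a small enough constant $\zeta$, the result satisfies (4) with $r_0=1/(2K)$.

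### 4.3 Iteration

Put $J=\lceil\log_2(n(1+r_0))\rceil$, $m=\lfloor n/(2J)\rfloor$, $r_j=2^{-j}r_0$ and $b_0=\beta_0$. Let $\mathcal S$ consist of the points of $\mathcal H$ with at most $s$ nonzero entries outside the support of $\beta_0$.

For $j=0,\dots,J-1$, apply Proposition 7 to $(b_j,r_j)$ on fresh data. Let $b_{j+1}$ be a nearest point of $\mathcal S$ to $b_j+r_j\hat a$; it is found by sorting. Output $\hat\beta=b_J/\|b_J\|$.

Since $b^*\in\mathcal S$, a successful stage gives $\|b_{j+1}-b^*\|\le2(r_j/4)=r_{j+1}$. The difference has at most $s'$ nonzero entries, so (5) holds at the next stage. Since $b_j\in\mathcal S$, every stage, successful or not, gives $\|b_{j+1}-b_j\|\le2r_j$.

Let $j_*\le J$ be the first index at which (9) fails. Then $r_{j_*}=\tilde O(\rho)$. With probability at least $1-1/n$, the initialization and all stages before $j_*$ succeed. On this event,
$$\|\hat\beta-\beta^*\|\le\|b_J-b^*\|\le r_{j_*}+\sum_{j\ge j_*}2r_j\le5r_{j_*}=\tilde O(\rho).$$
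By (A), every rule $d$ satisfies
$$\big|\operatorname{Reg}(d)-E[g1\{d\ne d^*\}]\big|\le\varepsilon.\tag{14}$$
Lemma 4 now gives the disagreement and regret bounds.

For the last assertion of the theorem, stop when $r_j\le r$. Give stage $j$ only the $m_j=\tilde O(\kappa r_j^{-1-2/\alpha})$ observations that (9) requires. That stage reads $O(m_jr_j)$ labels, and the initialization reads $\tilde O(s)$. Summing over $j$ completes the proof. ∎

## 5. Lower bounds

### 5.1 Proof of Theorem 2

The hard treatment effect has two parts. The first supplies the margin condition but is too weak to reveal the optimal rule. The second makes mistakes costly, but exploiting it requires solving a parity problem.

**Construction.** Fix $k$ and $\nu$, and put $s=k+1$. Write $X=(U,W)$ with $W\in[-1,1]^{p-1}$. For $|S|=k$ and $0<r\le1/(2k)$, define
$$T=U+r\sum_{j\in S}W_j=r(w-\theta),\qquad w=\sum_{j\in S}(W_j+1),\qquad\theta=k-U/r.$$
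The optimal rule will be $\operatorname{sign}T$. Its coefficient vector has norm between $1$ and $\sqrt2$.

Let $q$ be the least odd integer with $q\ge1/\alpha$, so $q\ge\eta$. Put $\Lambda=2\cdot15^q$. The slab
$$\Omega=\{1/\Lambda\le\theta\le2/\Lambda\}$$
depends only on $U$ and has probability $r/(2\Lambda)$. For $1\le i\le q$, let
$$h_i(z)=\begin{cases}e^{-i\Lambda(z+1)},&-1\le z\le0,\\ -(1-e^{-i\Lambda})/(i\Lambda),&0<z\le1.\end{cases}$$
Then $\int_{-1}^1h_i=0$ and $|h_i|\le1$. On $(0,1]$ we have $|h_i|\le1/\Lambda$. On $\Omega$ define
$$F=e^{-q\Lambda\theta}+\sum_{i=1}^q\binom qi(-1)^ie^{-(q-i)\Lambda\theta}\prod_{j\in S}h_i(W_j).$$

We claim that, on $\Omega$,
$$\operatorname{sign}F=\operatorname{sign}T,\qquad|F|\le\min(1,\Lambda|T|/r)^\eta.\tag{15}$$
If $W_j\le0$ for all $j\in S$, then $F=(e^{-\Lambda\theta}-e^{-\Lambda w})^q$, and (15) follows. Otherwise $w>1$, so $\Lambda T/r\ge1$. In that case
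$$|F-e^{-q\Lambda\theta}|\le2^q/\Lambda\le e^{-2q}/2.$$
Since $e^{-q\Lambda\theta}\in[e^{-2q},e^{-q}]$, we get $0<F<1$. This proves (15).

Let $c_0=\nu/(q2^{q+3})$, and take $Z\in\{\pm1\}$ with conditional mean
$$\tau_S=\tfrac14\operatorname{sign}(T)\min(|U|,2|T|)^{1/\alpha}+c_0r^\eta1_\Omega F.$$
Both terms have the sign of $T$, and $|\tau_S|\le1/2$. The variables $U$ and $T$ have densities at most $1/2$, so the first term gives (M). Condition (E) follows from (15) and $\eta\le1/\alpha$. The constants do not depend on $k,\nu,r$ or $p$. Thus $\tau_S$ defines a model in $\mathcal P_{s,p}$.

**A nearby model.** Put
$$\tau_0(U)=\tfrac14\operatorname{sign}(U)|U|^{1/\alpha},\qquad\tilde\tau_S=\tau_0(U)+c_0r^\eta1_\Omega F.$$
Since $|T-U|\le kr$,
$$|\tau_S-\tilde\tau_S|\le(2kr)^{1/\alpha}1\{|U|\le2kr\}.$$
Both means lie in $[-1/2,1/2]$. The Kullback–Leibler divergence between the two samples of size $n$ is therefore at most $Cn(2kr)^{1+2/\alpha}$. Choose $r=c_kn^{-\alpha/(2+\alpha)}$, with $c_k>0$ so small that their total variation distance is at most $0.01$.

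For $n$ adaptively chosen labels, the chain rule bounds the divergence by $Cn(2kr)^{2/\alpha}$. In that case take $r=c_kn^{-\alpha/2}$.

**Simulation.** Given a parity example $(x,y)$ in dimension $p-1$, proceed as follows.

1. Choose $i$ uniformly from $\{1,\dots,q\}$ and $U$ uniformly from $[-1,1]$.
2. Draw the $W_j$ independently, with densities $(1+x_jh_i(\cdot))/2$ on $[-1,1]$.
3. On $\Omega$, put
$$\tilde F=e^{-q\Lambda\theta}+\frac q\nu\binom qi(-1)^ie^{-(q-i)\Lambda\theta}\,y.$$
4. Draw $Z\in\{\pm1\}$ with mean $\tau_0(U)+c_0r^\eta1_\Omega\tilde F$.

The last step is valid because $c_0|\tilde F|\le1/4$. None of the steps uses $S$. Polynomially many bits of precision make the sampling error negligible.

Averaging over $x$ shows that $X$ is uniform and independent of $i$. Given $(i,X)$, the $x_j$ are independent with means $h_i(W_j)$.

In the parity case it follows that $E[\tilde F\mid X]=F$ on $\Omega$. The simulated observations then come from the model $\tilde\tau_S$. In the null case, $E[\tilde F\mid X]=e^{-q\Lambda\theta}>0$ on $\Omega$.

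**The test.** Run the supposed algorithm on simulated data, enforcing its time limit, and let $\hat d$ be its output. Consider
$$\psi=E[\tilde F\,1\{\hat d(X)=-1\}\mid\Omega],$$
where the expectation is over a fresh simulated observation. In the null case $\psi\ge0$ for every $\hat d$.

In the parity case, let $\delta_k=E[\max(-F,0)\mid\Omega]$. This is positive and does not depend on $r$, $p$ or $S$. With regret computed under $\tau_S$, (15) gives
$$\psi=-\delta_k+E[|F|1\{\hat d\ne\operatorname{sign}T\}\mid\Omega]\le-\delta_k+\frac{2\Lambda\operatorname{Reg}(\hat d)}{c_0r^{1+\eta}}.$$
By the supposed guarantee and the total variation bound, $\operatorname{Reg}(\hat d)=o(r^{1+\eta})$ with probability at least $0.74$. On that event, $\psi\le-\delta_k/2$ for large $p$.

We can sample $U$ directly from the slab. So $O_{k,\nu}(1)$ further examples estimate $\psi$ to within $\delta_k/8$ with probability $0.99$. Declare "parity" if the estimate is below $-\delta_k/4$.

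This test succeeds with probability greater than $2/3$ in both cases. Its running time is $O_{k,\nu}(p^{b'})$, with $b'$ independent of $k$ and $\nu$. This contradicts SP. ∎

### 5.2 Proof of Proposition 3

Choose at least $\max(2,e^{cs})$ unit vectors $v\in\mathbb R^{s-1}$ at pairwise distance at least $1/2$, padded with zeros. For $r\le1$ put
$$T_v=U+rv\cdot W,\qquad\tau_v=\tfrac14\operatorname{sign}(T_v)\min(|U|,2|T_v|)^{1/\alpha}.$$
As above, these models lie in $\mathcal P_{s,p}$. We have $\tau_v=\tau_0$ unless $|U|\le2r|v\cdot W|$. So each sample distribution has divergence at most
$$CnE(r|v\cdot W|)^{1+2/\alpha}\le Cnr^{1+2/\alpha}$$
from the one given by $\tau_0$.

Take $r=c(s/n)^{\alpha/(2+\alpha)}$. By Fano's inequality, or Le Cam's for bounded $s$, every estimator of $v$ errs with probability at least $1/3$ for some $v$. By Lemma 4, the rules $\operatorname{sign}T_v$ disagree pairwise with probability at least $cr$. This gives the first bound, and (1) gives the second. ∎

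## 6. Multistage trials

Qian and Murphy close by asking about sparse rules for multistage problems. Consider a trial with a fixed number $N$ of stages, histories $H_t$, binary treatments $A_t$ with known probabilities $\pi_t\ge\pi_0$, and final response $|R|\le1$. Let $Q_t$ be the optimal Q-functions, and put
$$\tau_t=\pi_0^N\{Q_t(H_t,1)-Q_t(H_t,-1)\}.$$

**Corollary 8.** Suppose that, under the trial distribution, each $\tau_t$ and its features $X_t$ satisfy the hypotheses of Theorem 1 with $\varepsilon=0$, $\eta=1/\alpha$ and sample size $\lfloor n/N\rfloor$. Then a polynomial-time algorithm returns $O(s)$-sparse linear rules whose Value is within
$$\tilde O\big((s/n)^{(1+\alpha)/(2+\alpha)}\big)$$
of the optimum, with probability $1-O(1/n)$. Here constants may also depend on $N$ and $\pi_0$. No model for any Q-function is needed.

*Proof.* Split the data into $N$ parts and work backward. At stage $t$, apply Theorem 1 to a fresh part with
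$$Z_t=\pi_0^N\,\frac{A_tR}{\pi_t}\prod_{j>t}\frac{1\{A_j=\hat d_j(H_j)\}}{\pi_j}.$$
Put $e_j=E[|\tau_j|1\{\hat d_j\ne d_j^*\}]$.

Telescoping the Bellman equations shows that the loss from following $\hat d_{t+1},\dots,\hat d_N$ equals the expected sum of the Q-function gaps at their mistakes. Changing measure to the trial distribution costs a factor of at most $\pi_0^{-N}$. Hence
$$E\big|E[Z_t\mid H_t]-\tau_t\big|\le C\sum_{j>t}e_j.$$
So (A) holds with $g=|\tau_t|$ and $\varepsilon=C\sum_{j>t}e_j$. Theorem 1 and (14) give
$$e_t=\tilde O\Big((s/n)^{(1+\alpha)/(2+\alpha)}+\sum_{j>t}e_j\Big).$$
Backward induction bounds every $e_t$. The same telescoping identity bounds the total loss in Value by $C\sum_te_t$. ∎

## 7. Scope

- The upper bounds are for two treatments and hold up to logarithmic factors.
- Condition (M) excludes ties of positive probability, which the margin condition in [1] permits. Condition (B) excludes rules that give everyone the same treatment.
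- Theorem 2 is conditional on SP and concerns the exponent of $n$.
- I do not prove that the factor $s^2$, which appears for sparse rules when $\eta<1/\alpha$, is necessary.
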